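\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\new}{\mathrm{new}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Stable reduction of curves in $\Zp$-towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X_n)$ be a $\Zp$-tower of curves over $\Cp$ that is not lifted from an \'etale tower in characteristic $p$. For all large $n$, we determine up to isogeny the reduction of the new part of the Jacobian of $X_n$. It depends only on the orders of the zeros of one differential form on the base curve.
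\end{abstract}

\maketitle

\section{Introduction}
Every curve of genus at least two over a $p$-adic field has a stable reduction, but the existence theorem does not say what that reduction is. For a cyclic cover of degree prime to $p$, it is governed by the position of the branch points (see \cite{BW}). For a cyclic cover of degree $p^n$, components appear far away from the branch points, and no general description of them is known. Iwasawa theory suggests fixing a tower and letting $n$ grow: {\it What is the stable reduction of the high layers of a $\Zp$-tower of $p$-adic curves?}

Explicit answers have been available when the degree or the number of branch points is minimal. Lehr and Matignon \cite{LM} treat degree $p$ covers of the line with equidistant branch points. Coleman and McCallum \cite{CM} treat the Fermat curves, and Obus \cite{Ob} treats three-point covers with cyclic Sylow $p$-subgroup. Arzdorf and Wewers \cite{AW} give an iterative procedure that finds a semistable model of a given cover.

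The work closest to ours is that of Lepage \cite{Le} on resolution of nonsingularities. He attaches a differential form to a $\Zp$-tower and shows that Artin--Schreier components appear in the high layers near its zeros.

In this article we determine the whole new part of the reduction, for any base curve, any branch locus and any prime $p$. Write $P_n$ for the Prym variety of $X_n\to X_{n-1}$. Over $\overline{\mathbf F}_p$, let $E$ be a supersingular elliptic curve, and for $p\nmid m$ let $H_m$ be the smooth projective curve $w^p-w=v^m$.

\begin{theorem}\label{thm:main}
Let $(X_n)$ be a $\Zp$-tower over a smooth projective curve $X/\Cp$, with branch locus $S$ and Hodge--Tate differential $\omega\in H^0(X,\Omega^1(S))$.
\begin{enumerate}
\item[(i)] We have $\omega=0$ if and only if the tower extends to a finite \'etale tower over a semistable model of $X$.
\item[(ii)] Suppose that $\omega\neq0$. Write $\dv(\omega)+S=\sum_i(m_i-1)z_i$ with distinct points $z_i$ and $m_i\geq2$, and let $m_i'$ be the prime-to-$p$ part of $m_i$. For $n\gg0$, the abelian variety $P_n$ has good reduction, and its reduction is isogenous to
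\[
\prod_i\left(J(H_{m_i'})^{p^{n-1}}\times E^{\varphi(p^n)(m_i-m_i')/2}\right).
\]
\end{enumerate}
\end{theorem}

Thus the high layers forget the reduction type of $X$ and the position of the branch points. The bound on $n$ depends on the tower, and we make no claim about the finitely many layers below it. In case (i), the question becomes one about \'etale towers in characteristic $p$, which we do not pursue.

Section~\ref{S:consequences} draws consequences of (ii). When no $m_i$ is divisible by $p$, we list the components of positive genus of the stable reduction itself. In general, the Newton slopes of $P_n$ eventually form a fixed finite set. This is quite unlike the towers in characteristic $p$ studied by Davis, Wan and Xiao \cite{DWX}, whose slopes equidistribute in $[0,1]$. For any curve of genus at least two, we show that the Jacobian of its maximal abelian \'etale cover of exponent $p^n$ has asymptotically supersingular reduction. Finally, for the curves $y^{p^n}=f$ over a finite extension of $\Q_p$, again with no $m_i$ divisible by $p$, we compute the action of wild inertia on the new part and obtain an exact formula for the growth of the Swan conductor.

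The proof of (ii) is a localization argument. A cover of degree $p^n$ can split over a disc only if $\omega$ has size at most $|p|^n$ there. We show that the size of $\omega$ is bounded below outside a fixed union of small discs. Outside these discs, the top layer $X_n\to X_{n-1}$ is therefore a homeomorphism of Berkovich spaces that is inseparable on residue curves, and it contributes nothing to $P_n$. On each of the discs, the tower has the form $y^{p^n}=1+u^m$. The discs with $m=1$ contribute nothing either, and the others are centered at the $z_i$.

It would be delicate to analyze these last discs directly when $p\mid m$. Instead, we run the same argument on the complete curve $y^{p^n}=1+u^m$, whose differential has a single zero. This identifies the contribution of the disc with a factor of a Fermat Jacobian, which complex multiplication computes.

The use of $\omega$ to locate components, and the computation in Lemma~\ref{lem:AS}, are due to Lepage. What we add is that no other part of the curve contributes, and the full contribution of a zero with $p\mid m_i$. The statement is an analogue of the principle of stationary phase of Laumon \cite{Lau}, a rigid analytic version of which was studied by Ramero \cite{Ra}.

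\textbf{Outlook.} Non-abelian towers can behave differently. In the tower of modular curves $X(p^n)$, a positive proportion of the genus comes from Igusa curves, which lie above the generic point of the reduction of the base.

\begin{question}
For which $p$-adic Lie towers of curves over $\Cp$ is the reduction of the Jacobian asymptotically supersingular?
\end{question}

\section{Setup and notation}
Throughout, $p$ is any prime, $\cO$ is the valuation ring of $\Cp$, and $k=\overline{\mathbf F}_p$ is its residue field. We put $\rho=|p|^{1/(p-1)}$ and fix a compatible system of primitive roots of unity $\zeta_{p^n}$.

Let $X$ be a smooth projective connected curve over $\Cp$. A \emph{$\Zp$-tower} over $X$ is a sequence of smooth projective connected curves $X=X_0\leftarrow X_1\leftarrow\cdots$ in which $X_n\to X$ is cyclic of degree $p^n$, and such that the set $S$ of points ramified in some $X_n$ is finite. Put $U=X\setminus S$. After a choice of generator of its Galois group, the tower is given by a class $\kappa\in H^1(U,\Zp(1))$.

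Fix $n\geq1$ and let $G'\subset\Gal(X_n/X)$ be the subgroup of order $p$. If $G'$ acts on a vector space in characteristic zero, or on a semiabelian variety up to isogeny, the superscript ``new'' denotes the complement of the $G'$-invariant part. Thus $P_n=J(X_n)^\new$, and $J(X_n)$ is isogenous to $J(X_{n-1})\times P_n$.

For a smooth projective curve $Y/\Cp$ and a point $y$ of type~2 of its Berkovich space $Y^\an$, let $Y_y$ be the smooth projective curve over $k$ whose function field is the residue field at $y$. We use the following standard facts; see \cite[Chapter~4]{Be}, \cite{BPR} and \cite{BL}.

\begin{theorem}\label{thm:structure}
\begin{enumerate}
\item[(a)] The special fiber of the semiabelian model of $J(Y)$ is an extension of $\prod_yJ(Y_y)$ by a torus of dimension $\dim H^1(Y^\an,\Q)$, with character group $H_1(Y^\an,\Z)$. This description is compatible with automorphisms of $Y$. The $Y_y$ of positive genus are the normalizations of the non-rational components of any semistable reduction of $Y$.
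\item[(b)] The pair $(X,S)$ has a \emph{skeleton}: a finite graph $\Gamma\subset X^\an$, whose vertices are points of type~2 and the points of $S$, such that $X^\an\setminus\Gamma$ is a disjoint union of open discs. The part of $X^\an$ that retracts to an open edge is an open annulus, or an open disc punctured at a point of $S$. Adding to $\Gamma$ the path to any point of type~2 gives another skeleton.
\end{enumerate}
\end{theorem}

For a smooth rigid space $V$ over $\Cp$, there is a functorial $\Zp$-linear \emph{Hodge--Tate map}
\[
\HT:H^1(V,\Zp(1))\longrightarrow H^0(V,\Omega^1),
\]
which sends the Kummer class $[F]$ of a unit $F$ to $dF/F$. If $V$ is a smooth projective curve, its image spans $H^0(V,\Omega^1)$ over $\Cp$. See \cite[\S3.3]{Sch}. The \emph{Hodge--Tate differential} of the tower is $\omega=\HT(\kappa)$. The next lemma says that it determines the tower locally (compare \cite{Le}).

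\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(a)] Let $D=\{|t|<1\}$ be an open disc in $U^\an$. There is $F\in1+t\cO[[t]]$ with $\omega=dF/F$ such that $X_n$ is given over $D$ by $y^{p^n}=F$ for all $n$. If $X_n\to X$ splits over $D$, then $|\omega/dt|\leq|p|^n$ on $D$.
\item[(b)] On a closed subannulus of an open annulus in $U^\an$ with coordinate $t$, we have $\kappa=a[t]+[F]$ with $a\in\Zp$ and $|F-1|<1$.
\item[(c)] The form $\omega$ lies in $H^0(X,\Omega^1(S))$ and has a nonzero residue at each point of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with (b). Let $A'$ be the closed subannulus, and choose a closed subannulus $A''$ containing it in its interior. The Picard group of $A''$ is trivial. Each unit on $A''$ is a constant times $t^jG$, where $|G-1|<1$ and the Laurent series $G$ has constant term $1$. Hence $\kappa\bmod p^n$ is represented by units $f_n$ with
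\[
f_1=t^{j_0}G_0,\qquad f_{n+1}=f_n\,(t^{j_n}G_n)^{p^n},
\]
where each $G_n$ is of this kind. On $A'$ we have $|G_n-1|\leq\theta$ for some $\theta<1$ independent of $n$. So $F=\prod_{n\geq0}G_n^{p^n}$ converges on $A'$, and its tail from the index $n$ onwards is a $p^n$-th power. This proves (b), with $a=\sum j_np^n$.

The same argument applies to closed subdiscs of $D$, with all $j_n=0$. The resulting functions $F$ satisfy $F(0)=1$ and $dF/F=\omega$, so they glue to an element of $1+t\cO[[t]]$. The identifications of $X_n$ with $y^{p^n}=F$ also glue, once they are normalized at $t=0$. If the cover splits, then $F=G^{p^n}$ with $G\in1+t\cO[[t]]$, and $\omega=p^n\,dG/G$. This proves (a).

For (c), let $t$ be a local parameter at a point of $S$, and let $a\in\Zp\setminus\{0\}$ be the local monodromy of $\kappa$ there. The class $\kappa-a[t]$ extends over a small disc around the point, so $\omega-a\,dt/t$ is holomorphic on that disc. We conclude by GAGA.
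\end{proof}

\section{The case $\omega=0$}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $\cX$ be a semistable model of $X$. A finite \'etale tower over $\cX$ splits over the residue disc of a smooth point. By Lemma~\ref{lem:local}(a), $\omega$ then vanishes on this disc, and hence everywhere.

Conversely, suppose that $\omega=0$. Then $S$ is empty by Lemma~\ref{lem:local}(c). In Lemma~\ref{lem:local}(a) we have $F=1$. In Lemma~\ref{lem:local}(b) we have $a\,dt/t+d\log F=0$, so $a=0$ and $F$ is constant. Thus the tower splits over every formal fiber of $\cX$, since these are open discs and open annuli. Let $\cX_n$ be the normalization of $\cX$ in $X_n$. It is finite over $\cX$, and its formal fibers are the connected components of the preimages of those of $\cX$. Every closed point of $\cX$ therefore has $p^n$ preimages. So $\Gal(X_n/X)$ acts freely on $\cX_n$, and the quotient map $\cX_n\to\cX$ is \'etale.
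\end{proof}

\section{The Fermat case}
For $m\geq1$, let $W_{m,n}$ be the smooth projective curve
\[
y^{p^n}=1+u^m,
\]
and put $A_{m,n}=J(W_{m,n})^\new$. These curves form a $\Zp$-tower over the $u$-line. Its branch locus is $\{u^m=-1\}\cup\{\infty\}$, and its differential is $mu^{m-1}du/(1+u^m)$. The divisor of Theorem~\ref{thm:main}(ii) is therefore $m-1$ times the point $u=0$. We now prove the theorem for this tower.

\begin{lemma}\label{lem:AS}
Suppose that $p\nmid m$. Let $\lambda=\zeta_p-1$ and choose $\gamma$ with $\gamma^m=p^{n-1}\lambda^p$. The locus $\cA=\{|y-1|\leq|\lambda|\}$ in $W_{m,n}^\an$ is an affinoid lying over $\{|u|\leq|\gamma|\}$. In the coordinates $w=(y-1)/\lambda$ and $v=u/\gamma$, its reduction is the affine curve $w^p-w=v^m$. The group $G'=\mu_p$ preserves $\cA$ and acts on the reduction through $w\mapsto w+1$. The $p^{n-1}$ translates of $\cA$ under $\mu_{p^n}/\mu_p$ are disjoint.
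\end{lemma}
\begin{proof}
Since $p/\lambda^{p-1}$ reduces to $-1$, we have $(1+\lambda w)^p=1+\lambda^pQ_1(w)$, where $Q_1\in\cO[w]$ reduces to $w^p-w$. Since $|\lambda^p|<\rho$, the linear term dominates in each further $p$-th power. Hence
\[
(1+\lambda w)^{p^n}=1+p^{n-1}\lambda^pQ_n(w),
\]
where $Q_n$ has the same reduction as $Q_1$. So $\cA$ is defined by $v^m=Q_n(w)$ and $|w|\leq1$, and the reduction of this equation is smooth. For the last two assertions, note that $\zeta_p(1+\lambda w)=1+\lambda(1+\zeta_pw)$, and that $|\zeta-1|>|\lambda|$ for $\zeta\in\mu_{p^n}\setminus\mu_p$.
\end{proof}

Write $\langle x\rangle$ for the fractional part of $x\in\Q/\Z$. If $x$ has order prime to $p$, let $s(x)$ be the average of the periodic sequence $\langle p^ex\rangle$, $e\geq0$.

\begin{proposition}\label{prop:fermat}
Let $m'$ be the prime-to-$p$ part of $m$, and let $n>\operatorname{ord}_p(m)$. Then $A_{m,n}$ has good reduction, isogenous to
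\[
J(H_{m'})^{p^{n-1}}\times E^{\varphi(p^n)(m-m')/2}.
\]
The slopes of the first factor are the numbers $s(j/m')$ for $0<j<m'$, each repeated $\varphi(p^n)$ times.
\end{proposition}
\begin{proof}
The curve $W_{m,n}$ is a quotient of a Fermat curve, and we recall the classical description of its Jacobian \cite[Chapter~1]{Lang}. Under $\mu_{p^n}\times\mu_m$, its first cohomology is the sum, with multiplicity one, of the characters
\[
(a,b)\in\tfrac1{p^n}\Z/\Z\times\tfrac1m\Z/\Z,\qquad a,\ b,\ a+b\neq0.
\]
The new part consists of the $\varphi(p^n)(m-1)$ pairs in which $a$ has order $p^n$ and $b\neq0$. If $(a,b)$ has order $M$, its orbit under $(\Z/M)^\times$ defines an isogeny factor with complex multiplication by $\Q(\mu_M)$. Up to complex conjugation, the indicator function of its CM type is
\begin{equation}\label{eq:type}
t\longmapsto\langle ta\rangle+\langle tb\rangle-\langle t(a+b)\rangle .
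\end{equation}
In particular $A_{m,n}$ has good reduction \cite{ST}.

Write $M=p^nM'$, and let $\Delta=(\Z/p^n)^\times\times\langle p\rangle$ be the decomposition group of $p$ in $(\Z/p^n)^\times\times(\Z/M')^\times$. By the Shimura--Taniyama formula \cite[Lemme~5]{Ta}, the slopes of the factor are the averages of \eqref{eq:type} over the cosets of $\Delta$.

We claim that $\langle tx\rangle$ has average $1/2$ over $t\in\Delta$ whenever $x\in\frac1M\Z/\Z$ has order divisible by $p$. Put $B(x)=\langle x\rangle-\frac12$ for $x\neq0$, and $B(0)=0$. Then $\sum_{j\bmod N}B(x+j/N)=B(Nx)$. Write $x=x'+x''$, where $x'$ has order prime to $p$ and $x''$ has order $p^e$ with $e\geq1$. We obtain
\[
\sum_{t\in(\Z/p^e)^\times}B(x'+tx'')=B(p^ex')-B(p^{e-1}x').
\]
The right-hand side sums to zero as $x'$ runs through an orbit of $\langle p\rangle$, which proves the claim.

The claim applies to $a$ and $a+b$, since both have order divisible by $p^n$. If $p$ divides the order of $b$, it also applies to $b$, and all slopes are $1/2$. There are $\varphi(p^n)(m-m')$ such pairs. An abelian variety over $k$ with all slopes $1/2$ is isogenous to a power of $E$, so these pairs give the second factor.

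The remaining pairs make up $A_{m',n}$, and by the claim their slopes are the numbers $s(b)$. Lemma~\ref{lem:AS} and Theorem~\ref{thm:structure}(a) show that $J(H_{m'})^{p^{n-1}}$ is an isogeny factor of the reduction of $J(W_{m',n})$. It lies in the new part because $H_{m'}/G'$ is rational. Its dimension is $\varphi(p^n)(m'-1)/2=\dim A_{m',n}$, so it is the whole new part.
\end{proof}

\section{The general case}
In this section $\omega\neq0$, and $z_i$, $m_i$ are as in Theorem~\ref{thm:main}(ii). The points $z_i$ lie in $U$ by Lemma~\ref{lem:local}(c).

\subsection{A family of discs}
Apply Lemma~\ref{lem:local}(a) to a disc centered at $z_i$. The function $F-1$ vanishes to order exactly $m_i$ at $z_i$. On a smaller disc, it is therefore the $m_i$-th power of a coordinate $u$. For small $\varepsilon\in|\Cp^\times|$, put $B_i=\{|u|<\varepsilon\}$, and let $B_{i,n}$ be its preimage in $X_n^\an$. For every $n$, we have a $\mu_{p^n}$-equivariant isomorphism
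\begin{equation}\label{eq:model}
B_{i,n}\cong\{|u|<\varepsilon\}\subset W_{m_i,n}^\an .
\end{equation}

Choose a skeleton of $(X,S)$. Take $\varepsilon$ so small that the closed discs $\{|u|\leq\varepsilon\}$ are disjoint from it and from one another. Let $\Gamma$ be the skeleton obtained by adding the paths to the boundary points of the $B_i$. Then each $B_i$ is a connected component of $X^\an\setminus\Gamma$, attached at a vertex.

We call the other components \emph{regular discs}. If $D=\{|t|<1\}$ is a regular disc, then $\omega/dt$ has no zeros on $D$. Its absolute value is therefore a constant $c_D>0$, which does not depend on the choice of $t$.

\begin{lemma}\label{lem:bound}
The infimum $c$ of the numbers $c_D$ is positive.
\end{lemma}
\begin{proof}
Let $x$ be a vertex of type~2. Choose a rational function $t$ with $|t(x)|=1$ whose reduction is a separating function on $X_x$. On all but finitely many of the discs $D$ attached at $x$, a translate of $t$ is a coordinate and $c_D=|(\omega/dt)(x)|$. So $c_D$ takes finitely many values on the regular discs attached at vertices.

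Now consider an open edge. On the corresponding annulus or punctured disc, write $\omega=h\,dt/t$. The function $h$ has no zeros, so $|h|=\beta|t|^j$ for some $\beta>0$ and $j\in\Z$. For a punctured disc, $j=0$ by Lemma~\ref{lem:local}(c). In both cases $|h|$ is bounded below. A disc $D$ attached along the edge has the form $t=a(1+t')$ with $|t'|<1$, and $c_D=|h(a)|$. Since $\Gamma$ has finitely many edges, the lemma follows.
\end{proof}

A \emph{small disc} is an open subdisc $\{|t-a|<\rho\}$ of a regular disc $\{|t|<1\}$. Let $V\subset X^\an$ be the union of the $B_i$ and of all the small discs. This is a disjoint union of open discs, and it does not depend on $n$.

\begin{lemma}\label{lem:small}
For every $n$, the preimage in $X_n^\an$ of a small disc is a disjoint union of open discs.
\end{lemma}
\begin{proof}
We may assume that the small disc is $\{|t|<\rho\}\subset D$. Let $F=1+\sum_{j\geq1}b_jt^j$ be as in Lemma~\ref{lem:local}(a). The derivative $F'=F\,\omega/dt$ has constant absolute value on $D$, so $|jb_j|\leq|b_1|$. Since $|j|\geq\rho^{j-1}$, we get $|b_j|\rho^{j-1}\leq|b_1|$. Thus $F-1$ maps the small disc isomorphically onto the open disc of radius $|b_1|\rho<1$. The preimage is then isomorphic to the subset $\{|y^{p^n}-1|<|b_1|\rho\}$ of the $y$-line, which is a disjoint union of open discs.
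\end{proof}

\subsection{Ramification outside the discs}

\begin{proposition}\label{prop:outside}
Suppose that $n\geq1$ and $|p|^n<c\rho$. Then $G'$ fixes every point $y\in X_n^\an$ that lies over $X^\an\setminus V$. If $y$ has type~2, then $G'$ acts trivially on $(X_n)_y$.
\end{proposition}
\begin{proof}
Let $x\notin V$ be a point of type~2. If $x\in\Gamma$, infinitely many regular discs are attached at $x$. Otherwise $x$ is the boundary point of a closed subdisc of radius $r\geq\rho$ in a regular disc $D$, and infinitely many open subdiscs of radius $r$ are attached at $x$. In both cases, there are infinitely many discs $\{|t'|<1\}$ attached at $x$ on which
\[
|\omega/dt'|\geq c\rho>|p|^n .
\]
By Lemma~\ref{lem:local}(a), the cover $X_n\to X$ splits over none of them.

Let $y$ lie over $x$. If its inertia group in $\Gal(X_n/X)$ were trivial, the extension of completed residue fields would be unramified. The map $(X_n)_y\to X_x$ would then be generically \'etale, and the cover would split over all but finitely many of the discs attached at $x$. So the inertia group is nontrivial. As $\Gal(X_n/X)$ is a cyclic $p$-group, the inertia group contains $G'$. This proves both assertions for points of type~2.

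The fixed locus of $G'$ is compact and stable under $\Gal(X_n/X)$, so it is the preimage of a closed subset of $X^\an$. Every point of $X^\an\setminus V$ is a limit of points of type~2 in $X^\an\setminus V$, as one sees by moving towards $\Gamma$ or along it. The first assertion follows.
\end{proof}

\subsection{Comparison with the Fermat case}

\begin{corollary}\label{cor:localize}
Suppose that $n\geq1$ and $|p|^n<c\rho$. Then the reduction of $P_n$ has toric rank $\sum_i\dim H^1_c(B_{i,n},\Q)^\new$, and its abelian quotient is isogenous to
\[
\prod_i\Bigl(\prod_{y\in B_{i,n}}J\bigl((X_n)_y\bigr)\Bigr)^\new .
\]
Here $H^1_c$ is compactly supported cohomology of the underlying topological space.
\end{corollary}
\begin{proof}
We take new parts in Theorem~\ref{thm:structure}(a). The points over $X^\an\setminus V$ contribute nothing to the abelian quotient, by Proposition~\ref{prop:outside}. The points over small discs have genus zero, by Lemma~\ref{lem:small}. This gives the second assertion.

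Let $V_n$ be the preimage of $V$ in $X_n^\an$. The group $G'$ acts trivially on its closed complement. The long exact sequence for the open subset $V_n$ therefore gives
\[
H^1(X_n^\an,\Q)^\new\cong H^1_c(V_n,\Q)^\new .
\]
An open disc has $H^1_c=0$, because its one-point compactification is contractible. By Lemma~\ref{lem:small}, only the $B_{i,n}$ contribute to the right-hand side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Choose $\varepsilon$ small enough for the given tower and also for each of the towers $(W_{m_i,n})_n$. For $n\gg0$, Corollary~\ref{cor:localize} applies to all of these towers. For $(W_{m_i,n})_n$ there is a single term, coming from the disc $\{|u|<\varepsilon\}$. By \eqref{eq:model}, this term equals the $i$-th term for $(X_n)$. Hence the reductions of $P_n$ and of $\prod_iA_{m_i,n}$ have the same toric rank and isogenous abelian quotients. The theorem now follows from Proposition~\ref{prop:fermat}.
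\end{proof}

\section{Components, slopes and conductors}\label{S:consequences}

\subsection{Components}
We keep the notation of the previous section. The genus of a component means the genus of its normalization.

\begin{corollary}\label{cor:components}
Suppose that $\omega\neq0$ and that no $m_i$ is divisible by $p$. For $n\gg0$, the components of positive genus of a semistable reduction of $X_n$ are the following:
\begin{enumerate}
\item[(a)] for each $i$, $p^{n-1}$ components with normalization $H_{m_i}$;
\item[(b)] one component above each component of positive genus for $X_{n-1}$, having the same genus as that component.
\end{enumerate}
The dual graphs for $X_n$ and $X_{n-1}$ have the same first Betti number.
\end{corollary}
\begin{proof}
For large $n$, the radius $|\gamma|$ in Lemma~\ref{lem:AS} is less than $\varepsilon$. So \eqref{eq:model} provides the components in (a). They lie over points of genus zero of $X_{n-1}^\an$, and by Theorem~\ref{thm:main} their genera add up to $\dim P_n=g(X_n)-g(X_{n-1})$.

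The genus of a curve is the first Betti number of its dual graph plus the sum of the genera of its components. The Betti number for $X_n$ is at least that for $X_{n-1}$. Above each point of positive genus of $X_{n-1}^\an$ there is at least one point, and every such point has at least the same genus. The count leaves no room for a strict inequality or for a further component.
\end{proof}

\subsection{Slopes}
Theorem~\ref{thm:main} and Proposition~\ref{prop:fermat} give the following.

\begin{corollary}\label{cor:slopes}
Suppose that $\omega\neq0$. For $n\gg0$, the Newton slopes of the reduction of $P_n$ are the numbers $s(j/m_i')$, for all $i$ and $0<j<m_i'$, each repeated $\varphi(p^n)$ times, together with $1/2$ repeated $\varphi(p^n)\sum_i(m_i-m_i')$ times. In particular, the toric rank and the $p$-rank of the reduction of $J(X_n)$ are eventually constant. If all $m_i$ equal $2$, then $P_n$ has supersingular reduction for $n\gg0$.
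\end{corollary}

\begin{theorem}\label{thm:division}
Let $X/\Cp$ have genus $g\geq2$, and let $Y_n\to X$ be its maximal abelian \'etale cover of exponent $p^n$. Then $J(Y_n)$ has an isogeny factor of dimension $(1-o(1))\,g(Y_n)$ with good supersingular reduction.
\end{theorem}
\begin{proof}
Let $H=H^1(X,\Zp(1))\cong\Zp^{2g}$. The canonical system has no base points. By Bertini's theorem, there is a nonzero polynomial on $H^0(X,\Omega^1)$ outside whose zero set every form is nonzero with simple zeros. Its composite with $\HT$ is a nonzero polynomial on $H$, because $\HT(H)$ spans $H^0(X,\Omega^1)$. So $\HT(\kappa)$ is nonzero with simple zeros for all $\kappa\in H$ outside a set of Haar measure zero.

A class $\chi\in H/p^nH$ of order $p^j>1$ defines a cyclic cover of $X$ of degree $p^j$. Call $\chi$ \emph{good} if the new part of the Jacobian of this cover has good supersingular reduction. Write a nonzero $\kappa\in H$ as $p^e\kappa_0$ with $\kappa_0\notin pH$. For $n>e$, the class $\kappa\bmod p^n$ defines the $(n-e)$-th layer of the tower of $\kappa_0$. By Corollary~\ref{cor:slopes}, for almost every $\kappa$ this class is good for all large $n$. By dominated convergence, the proportion of good classes in $H/p^nH$ tends to $1$.

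Up to isogeny, $J(Y_n)$ is the product of $J(X)$ and the new parts of the nontrivial cyclic subcovers. Each nonzero $\chi$ accounts for $g-1$ in the dimension, and the result follows.
\end{proof}

\subsection{Conductors}
Let $K$ be a finite extension of $\Q_p$, with wild inertia group $I^{\mathrm w}$, and let $\ell\neq p$ be a prime. Let $X/K$ be a smooth projective geometrically connected curve, and let $f\in K(X)^\times$ be a function that is not a $p$-th power in $\overline K(X)$. The curves
\[
X_n:\ y^{p^n}=f
\]
are defined over $K$, and over $\Cp$ they form a $\Zp$-tower with $\omega=df/f$. Let $R_{i,n}\subset X_n(\overline K)$ be the fiber over $z_i$. The Galois group of $K$ acts on $\bigsqcup_iR_{i,n}$ and preserves the multiplicities $m_i$. We obtain a permutation representation
\[
\Pi_n=\bigoplus_i\Q_\ell[R_{i,n}]^{\oplus(m_i-1)} .
\]
For a finite \'etale $K$-algebra $L=\prod L_j$ with residue degrees $f_j$, the Swan conductor of the associated permutation representation is
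\[
\sw(L)=\sum_j\bigl(\operatorname{ord}_K\operatorname{disc}(L_j/K)-[L_j:K]+f_j\bigr).
\]

\begin{theorem}\label{thm:conductor}
Suppose that no $m_i$ is divisible by $p$. For $n\gg0$, there is an isomorphism of representations of $I^{\mathrm w}$
\[
H^1(X_{n,\overline K},\Q_\ell)^\new\cong\Pi_n^\new .
\]
Consequently, there is an integer $\nu$ such that, for $n\gg0$,
\[
\Sw H^1(X_{n,\overline K},\Q_\ell)=\nu+\sum_z\operatorname{ord}_z(df/f)\cdot\sw\bigl(K(z)[y]/(y^{p^n}-f(z))\bigr),
\]
where $z$ runs through the closed points of $X$ at which $df/f$ vanishes.
\end{theorem}

Spencer \cite{Sp} proves a formula of this shape for covers of the line of degree less than $p$. There is no restriction on the degree of $f$ here.

\begin{proof}
For $Q\in R_{i,n}$, let $\cA(Q)$ be the connected component containing $Q$ of the locus $\{|y/y(Q)-1|\leq|\lambda|\}$ in $X_n^\an$. For large $n$, it is identified by \eqref{eq:model} with a translate of the affinoid of Lemma~\ref{lem:AS}. Thus $\cA(Q)=\cA(Q')$ if and only if $Q'\in G'Q$. The assignment $Q\mapsto\cA(Q)$ is Galois equivariant.

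By Theorem~\ref{thm:main} and Corollary~\ref{cor:components}, $H^1(X_{n,\overline K},\Q_\ell)^\new$ is the direct sum of the groups $H^1(H_{m_i},\Q_\ell)$, indexed by the orbits $G'Q$. Inertia acts on this sum through its action on the reductions of the $\cA(Q)$. The representation $\Pi_n^\new$ is also a direct sum indexed by these orbits. It therefore suffices to compare the two summands for $G'Q$ as representations of its stabilizer $\Sigma\subset I^{\mathrm w}$.

The group $I^{\mathrm w}$ fixes $\zeta_p$, so it commutes with $G'$. Hence there is a homomorphism $\sigma\mapsto g_\sigma$ from $\Sigma$ to $G'$ with $\sigma Q=g_\sigma Q$. The transformation $g_\sigma^{-1}\sigma$ fixes $Q$, and so it fixes the function $w=(y/y(Q)-1)/\lambda$. It acts $k$-linearly on the curve $w^p-w=v^{m_i}$, so it multiplies $v$ by an $m_i$-th root of unity. This root of unity is a character of the pro-$p$ group $\Sigma$, and it is trivial because $p\nmid m_i$. Thus $\sigma$ acts as $g_\sigma$ on both summands.

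As a representation of $G'$, the space $H^1(H_{m_i},\Q_\ell)$ has dimension $(p-1)(m_i-1)$ and no invariants, and its character is rational by the Lefschetz formula. It is therefore the sum of $m_i-1$ copies of $\Q_\ell[G'Q]^\new$. This proves the isomorphism.

The Swan conductor is additive and depends only on the restriction to $I^{\mathrm w}$. So $\Sw H^1(X_{n,\overline K},\Q_\ell)-\Sw\Pi_n$ is constant for large $n$, which is the stated formula.
\end{proof}

\begin{thebibliography}{DWX}

\bibitem[AW]{AW} K.~Arzdorf and S.~Wewers, \emph{Another proof of the semistable reduction theorem}, preprint, 2012.

\bibitem[BPR]{BPR} M.~Baker, S.~Payne and J.~Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Tropical and non-Archimedean geometry, Contemp. Math. \textbf{605}, Amer. Math. Soc., 2013.

\bibitem[Be]{Be} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. \textbf{33}, Amer. Math. Soc., 1990.

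\bibitem[BL]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Stable reduction and uniformization of abelian varieties}, I, Math. Ann. \textbf{270} (1985); II, Invent. Math. \textbf{78} (1984).

\bibitem[BW]{BW} I.~Bouw and S.~Wewers, \emph{Computing $L$-functions and semistable reduction of superelliptic curves}, Glasg. Math. J. \textbf{59} (2017).

\bibitem[CM]{CM} R.~Coleman and W.~McCallum, \emph{Stable reduction of Fermat curves and Jacobi sum Hecke characters}, J. Reine Angew. Math. \textbf{385} (1988).

\bibitem[DWX]{DWX} C.~Davis, D.~Wan and L.~Xiao, \emph{Newton slopes for Artin--Schreier--Witt towers}, Math. Ann. \textbf{364} (2016).

\bibitem[Lan]{Lang} S.~Lang, \emph{Complex multiplication}, Grundlehren Math. Wiss. \textbf{255}, Springer, 1983.

\bibitem[Lau]{Lau} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES \textbf{65} (1987).

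\bibitem[LM]{LM} C.~Lehr and M.~Matignon, \emph{Wild monodromy and automorphisms of curves}, Duke Math. J. \textbf{135} (2006).

\bibitem[Le]{Le} E.~Lepage, \emph{Resolution of nonsingularities for Mumford curves}, Publ. Res. Inst. Math. Sci. \textbf{49} (2013).

\bibitem[Ob]{Ob} A.~Obus, \emph{Fields of moduli of three-point $G$-covers with cyclic $p$-Sylow, I}, Algebra Number Theory \textbf{6} (2012).

\bibitem[Ra]{Ra} L.~Ramero, \emph{On a class of \'etale analytic sheaves}, J. Algebraic Geom. \textbf{7} (1998).

\bibitem[Sch]{Sch} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current developments in mathematics 2012, Int. Press, 2013.

\bibitem[ST]{ST} J.-P.~Serre and J.~Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. \textbf{88} (1968).

\bibitem[Sp]{Sp} H.~Spencer, \emph{Wild conductor exponents of curves}, preprint.

\bibitem[Ta]{Ta} J.~Tate, \emph{Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini (d'apr\`es T.~Honda)}, S\'eminaire Bourbaki, exp.~352 (1968/69).

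\end{thebibliography}

\end{document}
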